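\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title{Homogeneous solutions of stationary Navier-Stokes equations with logarithmic singularities on the unit sphere. Existence and classification without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $(-1)$-homogeneous solutions of the stationary Navier-Stokes equations in three dimensions with finitely many singular points on the unit sphere, near which the velocity grows logarithmically and the pressure is $o(1/\dist)$. No symmetry is assumed. Each singular point $P_j$ carries a weight $a_j$, and $\sum a_jP_j=0$. We prove that all such configurations with positive weights and $\sum a_j<32\pi$ occur, with any prescribed momentum flux in $\R^3$. Compactness fails at $32\pi$. When the weights are smaller than an absolute constant we classify all solutions: there is exactly one for each momentum flux. This extends \v{S}ver\'ak's theorem on Landau solutions. We also prove that solutions can only blow up by forming jets of flux $8\pi$, and that for positive weights $k$ jets require total weight at least $16\pi k(k-1)$, with equality only at critical points of the logarithmic energy. The results extend to radial forces given by measures on the sphere.
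\end{abstract}

\tableofcontents

\section{Introduction}

We are concerned with the incompressible stationary Navier-Stokes equations (NSE) in $\R^3$,
\begin{equation}\label{NS}
\left\{
\begin{split}
&-\Delta u+u\cdot\nabla u+\nabla p=0,\\
&\dive u=0.
\end{split}
\right.
\end{equation}
A solution is called $(-1)$-homogeneous if $u$ is homogeneous of degree $-1$ and $p$ of degree $-2$. We identify it with its restriction to the unit sphere $\Sp$. Points of $\Sp$ are denoted by $y$, and we write $u=v+u_re_r$, where $e_r=y$ and $v$ is tangent to $\Sp$. The \emph{momentum flux} of the solution is the vector
\begin{equation}\label{flux}
b=\int_{\Sp}Te_r,\qquad T=u\otimes u+pI-\nabla u-(\nabla u)^t .
\end{equation}

The basic examples are the jets found by Landau \cite{Landau} in 1944. They are
\[
u=\nabla_{\Sp}\vp_\alpha-(\Delta_{\Sp}\vp_\alpha)e_r,\qquad \vp_\alpha=-2\ln(1-\alpha\cdot y),\qquad \alpha\in\R^3,\ |\alpha|<1 .
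\]
The classical formula for their momentum flux (see \cite{survey}), expanded in a power series, reads
\begin{equation}\label{bLandau}
b=16\pi\alpha\sum_{l\ge0}\Big(\frac43-\frac1{2l+3}\Big)|\alpha|^{2l}.
\end{equation}
Thus $\alpha\mapsto b$ is a diffeomorphism of the unit ball onto $\R^3$. The following theorem is due to Tian and Xin \cite{TX} for axisymmetric solutions and to \v{S}ver\'ak in general.

\medskip
\noindent\textbf{Theorem A (\cite{Sverak})} \emph{A $(-1)$-homogeneous solution of (\ref{NS}) which is smooth on $\Sp$ is zero or a Landau solution. In particular, there is exactly one such solution for each $b\in\R^3$.}
\medskip

Li, Li and Yan \cite{LLY1} began the study of solutions with finitely many singularities on $\Sp$. Their existence and classification for arbitrary singular points is the first of the problems listed in the survey \cite{survey}. Axisymmetric solutions are treated in \cite{LLY1,LLY2,LLY3} by ODE methods. Without symmetry, it was shown in \cite{LLY4} that a singularity is removable if $u=o(|\ln d|)$, where $d$ is the distance to the singular point, and solutions with several singularities of order at least $1/d$ were obtained from the Liouville formula. That formula gives no solution with logarithmic growth, which is the weakest possible singular behavior and is called Type II. Yan \cite{Yan1,Yan2} recently developed the local theory of Type II singularities. It is proved in \cite{Yan2} that $u=O(d^{-\gamma})$ with $\gamma<1$ implies $u=O(|\ln d|)$, that the leading singular terms are axisymmetric if moreover $p=o(1/d)$, and that non-axisymmetric solutions of this kind exist near a ray.

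In this paper we study this class globally. Let $P_1,\dots,P_m\in\Sp$ be distinct, and let $d_j=\dist(\cdot,P_j)$. A \emph{logarithmic solution} is a $(-1)$-homogeneous solution of (\ref{NS}) in $C^\infty(\Sp\setminus\{P_1,\dots,P_m\})$ such that
\begin{equation}\label{class}
u=O(|\ln d_j|),\qquad p=o(1/d_j)\qquad\text{as } y\to P_j,\quad 1\le j\le m .
\end{equation}
To our knowledge, the only singular logarithmic solutions previously known on the whole sphere are the axisymmetric ones of \cite{LLY2}.

For a finite signed measure $\mu$ on $\Sp$, let $\|\mu\|$ be its total variation and $\bar\mu=\mu(\Sp)/4\pi$. Functions are identified with measures by means of the area element. We call $\mu$ \emph{balanced} if $\int y\,d\mu=0$. Our first result reduces the problem to the scalar equation
\begin{equation}\label{E}
-\Delta_{\Sp}w+\dive_{\Sp}(w\nabla_{\Sp}\vp)=\mu-\bar\mu,\qquad w=2-\Delta_{\Sp}\vp .
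\end{equation}
A solution of (\ref{E}) always means a distributional solution $\vp\in W^{2,4}(\Sp)$ with mean zero.

\begin{thm}\label{thm1}
For every logarithmic solution the limits $a_j=-2\pi\lim_{y\to P_j}u_r/\ln d_j$ exist and satisfy
\begin{equation}\label{balance}
a_1P_1+\dots+a_mP_m=0 .
\end{equation}
There is a solution $\vp$ of (\ref{E}), with $\mu=\sum a_j\delta_{P_j}$, such that
\begin{equation}\label{up}
u=\nabla_{\Sp}\vp+(w-2)e_r,\qquad p=w-2-\tfrac12|\nabla_{\Sp}\vp|^2-\tfrac12\bar\mu .
\end{equation}
Conversely, every solution of (\ref{E}) with this $\mu$ gives a logarithmic solution with these limits. The singularity at $P_j$ is removable if and only if $a_j=0$.
\end{thm}

We call the $a_j$ the \emph{weights}. The ray through $P_j$ pushes the fluid along itself with force $a_j/|x|$ per unit length, outward if $a_j>0$. Our two main results concern the existence and uniqueness of solutions with given weights.

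\begin{thm}\label{thm2}
Let $a_1,\dots,a_m>0$ satisfy (\ref{balance}) and $\sum a_j\le32\pi$, and exclude the case $m=2$, $a_1=a_2=16\pi$. Then for every $b\in\R^3$ there is a logarithmic solution with weights $a_j$ and momentum flux $b$. It can be chosen invariant under all orthogonal transformations which preserve $\sum a_j\delta_{P_j}$ and $b$.

On the other hand, if $m=2$ and $a_1=a_2\ge16\pi$, there is no axisymmetric logarithmic solution with these weights.
\end{thm}

\begin{thm}\label{thm3}
There is an absolute constant $\ep_*>0$ with the following property. If $\mu$ is balanced and $\|\mu\|\le\ep_*$, then the momentum flux is a homeomorphism from the set of all solutions of (\ref{E}) onto $\R^3$. In particular, if real numbers $a_j$ satisfy (\ref{balance}) and $\sum|a_j|\le\ep_*$, then for every $b\in\R^3$ there is exactly one logarithmic solution with weights $a_j$ and momentum flux $b$.
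\end{thm}

No bound on the solution or on $b$ is assumed in Theorem \ref{thm3}, and $\ep_*$ does not depend on the number or the position of the points. The case $\mu=0$ is Theorem A. From Theorems \ref{thm1} and \ref{thm3} we obtain

\begin{cor}
A set $\{P_1,\dots,P_m\}$ is the exact singular set of a logarithmic solution if and only if (\ref{balance}) holds for some nonzero numbers $a_1,\dots,a_m$. This is the case for any $m\ge4$ points no three of which lie on a great circle.
\end{cor}

\begin{rmk}
The nonexistence part of Theorem \ref{thm2} is contained in \cite{LLY2}; we include a short proof. It shows that the first part, which includes the assertion on symmetry, is false for any constant larger than $32\pi$. We do not claim that non-symmetric solutions cease to exist there. We also do not know whether uniqueness holds in the whole range of Theorem \ref{thm2}, and we do not treat Type II singularities with pressure of order $1/d$.
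\end{rmk}

For general $\mu$, equation (\ref{E}) is equivalent to the NSE with a radial force,
\begin{equation}\label{NSF}
-\Delta u+u\cdot\nabla u+\nabla p=|x|^{-3}\mu(x/|x|)\,e_r,\qquad \dive u=0\qquad\text{in }\R^3\setminus\{0\};
\end{equation}
see Proposition \ref{prop}. We measure the size of $\mu$ by the numbers
\[
M_\kappa(\mu)=\kappa^{-1}\big(\mu-\bar\mu+\kappa(\kappa+2)\big)^+(\Sp),\qquad\kappa>0 .
\]
Note that $M_\kappa(\mu)\ge4\pi(\kappa+2)$, and that
\begin{equation}\label{Mpos}
M_\kappa(\mu)=4\pi(\kappa+2)\qquad\text{if }\mu\ge0\text{ and }\mu(\Sp)\le4\pi\kappa(\kappa+2).
\end{equation}
For a subgroup $\Gamma$ of $O(3)$, let $k(\Gamma)\in[2,\infty]$ be the least number of points in a $\Gamma$-invariant subset of $\Sp$ whose convex hull contains the origin. It is $2$ for the trivial group, and $4$, $6$, $12$ for the symmetry groups of the tetrahedron, octahedron and icosahedron.

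\begin{thm}\label{thm4}
Let $\mu$ be balanced and $\Gamma$-invariant, let $b\in\R^3$ be fixed by $\Gamma$, and put $k=k(\Gamma)$. Assume either

(i) $M_\kappa(\mu)<8\pi k$ for some $\kappa>0$; or

(ii) $\mu\ge0$, $\mu(\Sp)\le16\pi k(k-1)$, and $\mu$ is not a sum of $k$ atoms of mass $16\pi(k-1)$.

\noindent Then (\ref{E}) has a $\Gamma$-invariant solution with momentum flux $b$.
\end{thm}

Adding a constant to $\mu$ does not change (\ref{E}). Hence, if $\mu$ is a smooth balanced function with $\bar\mu-\min\mu\le8$, then (\ref{NSF}) has a smooth $(-1)$-homogeneous solution for every $b$. Theorems \ref{thm2}--\ref{thm4} rest on the following description of sequences of solutions.

\begin{thm}\label{thm5}
Let $\vp_n$ solve (\ref{E}) with measures $\mu_n$, where $\|\mu_n\|$ is bounded and $\mu_n\rightharpoonup\mu$. Let $b_n$ be the momentum flux of $\vp_n$. Along a subsequence there are $k\ge0$ distinct points $Q_i$ and $w\in L^1(\Sp)$ such that $w_n$ is bounded in $L^4_{loc}(\Sp\setminus\{Q_1,\dots,Q_k\})$ and
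\[
w_n\rightharpoonup w+8\pi(\delta_{Q_1}+\dots+\delta_{Q_k}).
\]
Moreover:

(i) If $k=0$, then $\vp_n$ converges in $W^{2,4}(\Sp)$.

(ii) If $k\ge1$ and $b_n$ is bounded, then the convex hull of the $Q_i$ contains the origin. In particular $k\ge2$.

(iii) $8\pi k\le\liminf M_\kappa(\mu_n)$ for every $\kappa>0$.

(iv) If $\mu_n\ge0$ and $k\ge2$, then $\mu(\Sp)\ge16\pi k(k-1)$. In the case of equality, $\mu=16\pi(k-1)\sum\delta_{Q_i}$, the configuration $(Q_i)$ is a critical point of $\sum_{i\ne j}\ln|Q_i-Q_j|$ on $(\Sp)^k$, and the velocities converge in $L^1_{loc}(\Sp\setminus\{Q_1,\dots,Q_k\})$ to the potential flow $-2\sum\nabla\ln(|x|-x\cdot Q_i)$.
\end{thm}

The bound in (iv) is attained for $k=2,4,6,12$; see Remark \ref{rmksharp}.

The main observation is that, for every $\kappa>0$, the function $\zeta=w+\kappa$ satisfies
\begin{equation}\label{KS}
\kappa\zeta-\Delta_{\Sp}\zeta+\dive_{\Sp}(\zeta\nabla_{\Sp}\vp)=\nu,\qquad-\Delta_{\Sp}\vp=\zeta-(\kappa+2),
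\end{equation}
where $\nu=\mu-\bar\mu+\kappa(\kappa+2)$. This is one implicit time step, of length $1/\kappa$, of the Keller-Segel system of chemotaxis on $\Sp$. It yields an $L^1$ bound for every solution. The total mass $4\pi(\kappa+2)$ always exceeds the critical mass $8\pi$, and concentration does occur, already for Landau solutions. But a single concentration point forces $|b|\to\infty$. So for prescribed $b$ compactness holds up to the mass $16\pi$, which corresponds to $\kappa=2$ and $\mu(\Sp)=32\pi$.

Several tools come from earlier work. The proof that $v$ is a gradient is \v{S}ver\'ak's \cite{Sverak}. The use of $\ep$-regularity and of a symmetrized weak formulation follows Senba and Suzuki \cite{SS,Suzuki}. The scheme of quantization and degree is modeled on the theory of mean field equations \cite{BM,LS,Li}, where normalized differences have also been used to prove uniqueness of bubbling solutions \cite{BJLY}.

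There are other works on homogeneous solutions with homogeneous forces. Small forces in $\R^3$ were studied by Decaster and Iftimie \cite{DI}. Shi \cite{Shi} constructed axisymmetric solutions for small axisymmetric forces and proved nonexistence results for some large ones. The breakdown of conical flows at a finite Reynolds number goes back to Goldshtik \cite{Gold} and Serrin \cite{Serrin}. In dimensions $n\ge4$ no restriction on the size of a Lipschitz force is needed \cite{BGLWX,GLWX}.

The paper is organized as follows. In Section 2 we derive (\ref{E}) and prove Theorem \ref{thm1}. In Section 3 we establish a priori estimates and prove Theorem \ref{thm5}. Theorems \ref{thm2} and \ref{thm4} are proved in Section 4, and Theorem \ref{thm3} in Section 5.

\section{Reduction of equations}

From now on $\nabla$, $\dive$, $\Delta$ and integrals are those of $\Sp$ unless the domain is $\R^2$, and $B_R(Q)$ is a geodesic ball. Let $G(y,z)=-\frac1{2\pi}\ln|y-z|$, so that $-\Delta G(\cdot,z)=\delta_z-\frac1{4\pi}$. If $w=2-\Delta\vp$, then
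\begin{equation}\label{green}
\nabla\vp(y)=\int\nabla_yG(y,z)w(z)\,dz,\qquad|\nabla_yG(y,z)|\le\frac C{\dist(y,z)},
\end{equation}
and the integral is unchanged when a constant is added to $w$. We will use the next lemma several times.

\begin{lem}\label{lemFP}
Let $V$ be a bounded vector field on $\Sp$ or on $\R^2$. Let $h\in W^{1,2}_{loc}$ solve $-\Delta h+\dive(hV)=0$, and assume $h^+\in L^1$. Then either $h>0$ everywhere or $h\le0$ everywhere. In particular, if $h\in L^1$ and $\int h=0$, then $h=0$.
\end{lem}

\begin{proof}
Let $\chi\ge0$ be a test function and $\theta_\ep=\min\{h^+/\ep,1\}$. Testing the equation with $\chi\theta_\ep$ gives
\[
\int\theta_\ep(\nabla h-hV)\cdot\nabla\chi=-\frac1\ep\int_{\{0<h<\ep\}}\chi\,(|\nabla h|^2-hV\cdot\nabla h)\le\frac\ep4\int\chi|V|^2 .
\]
Hence $\Delta h^+-\dive(h^+V)$ is a nonnegative measure. Its total mass is zero. On $\Sp$ this is clear, and on $\R^2$ it follows by testing with cutoff functions of large balls, since $h^+\in L^1$. So $h^+$ is a nonnegative solution, and the Harnack inequality \cite[Theorem 8.20]{GT} gives the conclusion.
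\end{proof}

\begin{prop}\label{prop}
The $(-1)$-homogeneous distributional solutions of (\ref{NSF}) with $u\in W^{1,s}(\Sp)$ and $p\in L^s(\Sp)$ for all $s<2$ are exactly the pairs (\ref{up}), where $\vp$ solves (\ref{E}). If a solution exists, then $\mu$ is balanced, $w-\int G(\cdot,z)\,d\mu(z)$ is H\"older continuous, $\vp$ is smooth wherever $\mu$ is smooth, and
\begin{equation}\label{b}
b=\int\big(u_r^2+3u_r-\tfrac12|\nabla\vp|^2\big)\,y=\int\big(w^2-w-\tfrac12|\nabla\vp|^2\big)\,y .
\end{equation}
\end{prop}

\begin{proof}
The divergence free condition is $\dive v=-u_r$. Put $w=u_r+2$. The radial, mixed and tangential parts of the tensor $T$ in (\ref{flux}) are
\[
T_{rr}=u_r^2+p+2u_r,\qquad j=wv-\nabla w,\qquad S=v\otimes v+(p-2u_r)I-2\Def v,
\]
where $\Def v$ is the symmetrized covariant derivative. Since $T$ has degree $-2$, its Euclidean divergence on $\Sp$ equals
\begin{equation}\label{divT}
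(\dive j-\operatorname{tr}S)\,e_r+(\dive S+j).
\end{equation}
Let $J$ be the rotation of tangent vectors by $\pi/2$, let $\omega=-\dive Jv$ be the curl of $v$, and let $B=p+\frac12|v|^2-u_r$. We have $\operatorname{tr}S=2B$, and
\[
2\dive\Def v=2\nabla\dive v+J\nabla\omega+2v,\qquad\nabla_vv=\tfrac12\nabla|v|^2+\omega Jv .
\]
Therefore the momentum equation in (\ref{NSF}) is equivalent to
\begin{equation}\label{sys}
-\Delta w+\dive(wv)=2B+\mu,\qquad\nabla B=J(\nabla\omega-\omega v).
\end{equation}
The products are well defined because $u\in L^q$ for all $q<\infty$.

The curl of the second equation is $-\Delta\omega+\dive(\omega v)=0$. Since $\omega v\in L^s$ for all $s<2$, we get $\omega\in W^{1,s}$. Thus the curl and the divergence of $v$ lie in every $L^q$, so $v$ is bounded and $\omega\in W^{1,2}$. As $\int\omega=0$, Lemma \ref{lemFP} gives $\omega=0$. Hence $v=\nabla\vp$ with $\vp\in W^{2,4}$, and $B$ is constant. Integrating the first equation of (\ref{sys}) gives $2B=-\bar\mu$. This proves (\ref{E}) and (\ref{up}).

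Conversely, let $\vp$ solve (\ref{E}). Then $w\nabla\vp\in L^4$, so $w-\int G\,d\mu\in W^{1,4}\subset C^{1/2}$. In particular $w\in W^{1,s}$ for all $s<2$, and (\ref{up}) satisfies (\ref{sys}). Local smoothness follows by bootstrapping.

Next, $\nabla^2y_i=-y_iI$, and $\nabla\vp\otimes\nabla\vp-\frac12|\nabla\vp|^2I$ is traceless with divergence $\Delta\vp\nabla\vp$. So for every $\vp\in W^{2,4}$,
\begin{equation}\label{KW}
\int\Delta\vp\,\nabla\vp\cdot\nabla y_i=0,\qquad i=1,2,3 .
\end{equation}
Equation (\ref{E}) can be written as
\begin{equation}\label{E2}
\Delta(\Delta+2)\vp=\mu-\bar\mu+\dive(\Delta\vp\nabla\vp).
\end{equation}
Testing with $y_i$ shows that $\mu$ is balanced. Then $\int j_i=\int j\cdot\nabla y_i=-\int y_i\,d\mu=0$, so $b=\int T_{rr}\,y$. This gives (\ref{b}).
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm1}:}
Let $(u,p)$ be a logarithmic solution. Rescaling balls of radius comparable to $d_j$ and using interior estimates for the Stokes system, as in \cite[Lemma 2.1]{LLY4}, we get $|\nabla u|=O(|\ln d_j|/d_j)$. Hence $u\in W^{1,s}$ and $p\in L^s$ for all $s<2$, and $\dive v=-u_r$ on $\Sp$. The distribution (\ref{divT}) lies in $W^{-1,s}$ and is supported at the points $P_j$. It is therefore of the form $\sum(a_jP_j+F_j)\delta_{P_j}$, with $a_j\in\R$ and $F_j$ tangent to $\Sp$ at $P_j$.

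We claim that $F_j=0$. In normal coordinates $z$ at $P_j$, let $\chi_\ep=\ep\chi(z/\ep)$, where $\chi\in C_c^\infty(\R^2)$ and $\nabla\chi(0)=F_j$. We test the tangential part of (\ref{divT}) with $\nabla\chi_\ep$, and use
\[
\int\Def v:\nabla^2\chi_\ep=-\int u_r\Delta\chi_\ep-\int v\cdot\nabla\chi_\ep .
\]
This gives
\[
|F_j|^2=-\int\nabla^2\chi_\ep(v,v)-\int p\,\Delta\chi_\ep+\int(u_rv-\nabla u_r)\cdot\nabla\chi_\ep .
\]
Since $|\nabla\chi_\ep|\le C$ and $|\nabla^2\chi_\ep|\le C/\ep$, the right side tends to zero by (\ref{class}).

So $(u,p)$ solves (\ref{NSF}) with $\mu=\sum a_j\delta_{P_j}$. By Proposition \ref{prop}, $v$ is bounded and $u_r=-\frac{a_j}{2\pi}\ln d_j+O(1)$ near $P_j$. All the assertions now follow from that proposition. \qed

\section{Asymptotic behavior of sequences of solutions}

\subsection{A priori estimates}

Let $\vp$ solve (\ref{E}) and let $v=\nabla\vp$. Fix $\kappa>0$ and put $\zeta=w+\kappa$. Since $\dive(\kappa v)=\kappa(\kappa+2)-\kappa\zeta$, system (\ref{KS}) holds.

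\begin{lem}\label{lemL1}
We have $\kappa\int\zeta^\pm\le\nu^\pm(\Sp)$ and $\int(\zeta^-)^{3/2}\le C(1+\|\nu\|)$.
\end{lem}

\begin{proof}
The function $g=\dive(\zeta v)+\kappa\zeta$ is integrable, and $-\Delta\zeta+g=\nu$. Let $\theta$ be a bounded nondecreasing Lipschitz function on $\R$. We apply the heat semigroup $e^{t\Delta}$ to the equation, multiply by $\theta(e^{t\Delta}\zeta)$, drop the nonnegative gradient term, and let $t\to0$. This gives
\[
\int\theta(\zeta)g\le(\sup\theta)\,\nu^+(\Sp)-(\inf\theta)\,\nu^-(\Sp).
\]
With $\Theta(s)=\int_0^st\theta'(t)\,dt$, we have $\int\theta(\zeta)\dive(\zeta v)=-\int v\cdot\nabla\Theta(\zeta)$. So the left side equals
\[
\int\Theta(\zeta)(\kappa+2-\zeta)+\kappa\int\zeta\theta(\zeta).
\]
For $\theta(s)=\pm\min\{s^\pm/\ep,1\}$ we have $0\le\Theta\le\ep$, and the first assertion follows as $\ep\to0$. For $\theta(s)=(1+s^-)^{-1/2}-1$, the function $\Theta$ is nonnegative, vanishes for $s\ge0$, and is at least $c|s|^{1/2}$ for $s\le-1$. We obtain $\int\zeta^-\Theta(\zeta)\le\|\nu\|$, which gives the second assertion.
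\end{proof}

Let $\|\mu\|\le K$. Taking $\kappa=1$, we get $\|w\|_1\le C(K)$. Moreover,
\[
\int|\nabla\vp|^2=\int\vp w\le\|\vp\|_\infty\|w\|_1\le C(K)\|w\|_{4/3}\le C(K)\|w\|_2^{1/2}.
\]
Hence, by (\ref{b}),
\begin{equation}\label{bapprox}
\Big|b-\int w^2y\Big|\le C(K)\big(1+\|w\|_2^{1/2}\big).
\end{equation}

\begin{lem}\label{lemeps}
There is an absolute constant $\ep_0\in(0,1)$ such that, if $\|\mu\|\le K$, $0<R\le1$ and $\int_{B_{2R}(Q)}|w|\le\ep_0$, then $\|w\|_{L^4(B_R(Q))}\le C(K)R^{-3/2}$.
\end{lem}

\begin{proof}
We dilate all distances by $1/R$ and replace $w$ by $R^2w$. This preserves $\|w\|_1$, formula (\ref{green}), and the left side of the first equation in (\ref{E}). The right side becomes a measure $\tilde\mu$ with $\|\tilde\mu\|\le2KR^2$. We work on the dilated ball $B_2$, where all constants below are independent of $R$. We write $C_0$ for absolute constants and $C$ for constants depending on $K$.

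Write $v=v_1+v_2$, where $v_1$ is the contribution of $B_2$ to (\ref{green}). Then
\[
\|v_1\|_{L^{2,\infty}}\le C_0\ep_0,\qquad\|v_2\|_{L^\infty(B_{3/2})}+\|v\|_{L^{3/2}(B_2)}\le C .
\]
Let $\eta\in C_c^\infty(B_{3/2})$ satisfy $0\le\eta\le1$ and $\eta=1$ on $B_1$. The function $Z=\eta^9w$ solves
\[
-\Delta Z=-\dive(Zv_1)-\dive(Zv_2+2w\nabla\eta^9)+\big(\eta^9\tilde\mu+w\Delta\eta^9+wv\cdot\nabla\eta^9\big).
\]
We represent $Z(y)$ by the kernel $G(y,z)-G(y_0,z)$, with $y_0\in\partial B_2$. For $y,z\in B_{3/2}$ this kernel is bounded by $C_0(1+|\ln\dist(y,z)|)$, and its gradient by $C_0/\dist(y,z)$. By the H\"older and convolution inequalities in Lorentz spaces \cite{ONeil}, multiplication maps $L^4\times L^{2,\infty}$ to $L^{4/3,4}$, and the kernel $1/\dist$ maps $L^{4/3,4}$ to $L^4$. So the first term contributes at most $C_0\ep_0\|Z\|_4$ to $\|Z\|_4$. The second contributes at most $C\|\eta^8w\|_{4/3}$. The third is a measure of mass at most $C+C\|\eta^8w\|_3$. Since $\|\eta^8w\|_3\le\|Z\|_4^{8/9}\|w\|_1^{1/9}$, we find
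\[
\|Z\|_4\le C_0\ep_0\|Z\|_4+C\|Z\|_4^{8/9}+C .
\]
As $\|Z\|_4$ is finite, the lemma follows if $C_0\ep_0\le\frac12$.
\end{proof}

Finally, we test (\ref{KS}) with $\chi\in C^\infty(\Sp)$, insert (\ref{green}), and symmetrize in $y$ and $z$. We obtain
\begin{equation}\label{sym}
\int\chi\,d\nu=\int(\kappa\chi-\Delta\chi)\zeta+\frac1{4\pi}\iint K_\chi(y,z)\zeta(y)\zeta(z)\,dy\,dz,
\end{equation}
where
\[
K_\chi(y,z)=\frac{(y-z)\cdot(\nabla\chi(y)-\nabla\chi(z))}{|y-z|^2}.
\]
This kernel is bounded by the Lipschitz constant of $\nabla\chi:\Sp\to\R^3$. If $\chi=c+e\cdot y$ on a ball, with $c\in\R$ and $e\in\R^3$, then for $y,z$ in that ball
\begin{equation}\label{affine}
\Delta\chi=-2e\cdot y,\qquad K_\chi(y,z)=-\tfrac12e\cdot(y+z).
\end{equation}

\subsection{Proof of Theorem \ref{thm5}}

Fix $\kappa>0$. By Lemma \ref{lemL1} we may assume that $\zeta_n\rightharpoonup\zeta_\infty$ and $|\zeta_n|\rightharpoonup\lambda$ as measures. Since $\zeta_n^-$ is bounded in $L^{3/2}$, the measures $\zeta_\infty$ and $\lambda$ have the same atomic part.

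We first show that every atom has mass $8\pi$. Let $Q\in\Sp$ and $\sigma=\lambda(\{Q\})$. We use (\ref{sym}) with $\chi=\eta\,|y-Q|^2=\eta\,(2-2Q\cdot y)$, where $\eta$ is a standard cutoff function supported in $B_R(Q)$ and equal to $1$ on $B_{R/2}(Q)$. Then $|\chi|\le R^2$, while $|\Delta\chi|$ and $|K_\chi|$ are bounded independently of $R$. For $\ep<R/2$, split $\Sp$ into $D=B_\ep(Q)$, $A=B_R(Q)\setminus D$ and $E=\Sp\setminus B_R(Q)$.

By (\ref{affine}), $\Delta\chi=4+O(\ep^2)$ on $D$ and $K_\chi=2+O(\ep^2)$ on $D\times D$. On $E\times E$ the kernel vanishes, and on $D\times E$ it is $O(\ep/R)$. The terms involving $A$ are bounded in the limit by $C\lambda(\overline{B_R(Q)}\setminus\{Q\})$. Letting $n\to\infty$, then $\ep\to0$, then $R\to0$, we get
\[
0=-4\sigma+\frac{\sigma^2}{2\pi}.
\]
Thus $\sigma=0$ or $8\pi$, and there are finitely many atoms $Q_1,\dots,Q_k$. Lemma \ref{lemeps} applies near every other point. This proves the local $L^4$ bound and the form of the limit.

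(i) If $k=0$, then $\vp_n$ is bounded in $W^{2,4}$. By (\ref{E}) it is bounded in $W^{3,3/2}$, which embeds compactly in $W^{2,4}$.

(ii) If $k\ge1$, then $\|w_n\|_2\to\infty$, since the limit is not a function. So every limit point of the probability measures $w_n^2/\|w_n\|_2^2$ has the form $\sum t_i\delta_{Q_i}$, with $t_i\ge0$ and $\sum t_i=1$. If $b_n$ is bounded, (\ref{bapprox}) gives $\sum t_iQ_i=0$.

(iii) By Lemma \ref{lemL1}, $8\pi k\le\liminf\int(w_n+\kappa)^+\le\liminf M_\kappa(\mu_n)$ for every $\kappa>0$.

(iv) If $\mu(\Sp)<16\pi k(k-1)$, choose $\kappa<2(k-1)$ with $\mu(\Sp)<4\pi\kappa(\kappa+2)$. By (\ref{Mpos}), $M_\kappa(\mu_n)=4\pi(\kappa+2)<8\pi k$ for large $n$, which contradicts (iii).

In the case of equality take $\kappa=2(k-1)$. Then $\nu_n-\mu_n$ is a constant tending to zero, so $\int\zeta_n^-\to0$. Also $\int\zeta_n=4\pi(\kappa+2)=8\pi k$. Hence $\lambda=\zeta_\infty=8\pi\sum\delta_{Q_i}$. Let $\chi=c_i+e_i\cdot y$ near each $Q_i$, with $e_i\cdot Q_i=0$. By (\ref{affine}), $K_\chi$ is continuous near all the points $(Q_i,Q_j)$, and the limit of (\ref{sym}) is
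\[
\int\chi\,d\mu=8\pi\kappa\sum_i\chi(Q_i)+16\pi\sum_{i\ne j}\frac{(Q_i-Q_j)\cdot(e_i-e_j)}{|Q_i-Q_j|^2}.
\]
The functions $\chi$ with all $e_i=0$ are dense in $C(\Sp)$, so $\mu=8\pi\kappa\sum\delta_{Q_i}$. Then the last sum vanishes for all tangent vectors $e_i$, which means that $(Q_i)$ is critical. Away from the $Q_i$, the radial velocities $\zeta_n-\kappa-2$ tend to $-2k$ in $L^1_{loc}$. By (\ref{green}), the tangential velocities tend to $-2\sum\nabla\ln(1-y\cdot Q_i)$ in $L^1$. This is the stated potential flow. \qed

\section{Existence of solutions with prescribed singularities}

\noindent\emph{Proof of Theorem \ref{thm4}:}
Let $\mathbf X$ be the space of $\Gamma$-invariant functions in $W^{2,4}(\Sp)$ with mean zero. Let $\mathcal G$ be the inverse of $\Delta(\Delta+2)$ on distributions orthogonal to $1,y_1,y_2,y_3$. For $t\in[0,1]$ and $\vp\in\mathbf X$ define
\[
\mathcal T_t(\vp)=\mathcal G\big[t(\mu-\bar\mu)+\dive(\Delta\vp\nabla\vp)\big]+\ell_t(\vp)\cdot y,
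\]
where
\[
\ell_t(\vp)=\frac1{8\pi}\Big(tb-\int\big((\Delta\vp)^2-\tfrac12|\nabla\vp|^2\big)\,y\Big).
\]
The argument of $\mathcal G$ is orthogonal to $1,y_1,y_2,y_3$, by (\ref{KW}) and because $\mu$ is balanced. It lies in $W^{-1,3/2}$, so its image lies in $W^{3,3/2}$. The vector $\ell_t(\vp)$ is fixed by $\Gamma$. Hence $\mathcal T:[0,1]\times\mathbf X\to\mathbf X$ is continuous and compact.

If $\ell\cdot y$ is the component of $\vp$ along the first spherical harmonics, then $-3\int(\Delta\vp)\,y=6\int\vp\,y=8\pi\ell$. So by (\ref{E2}) and (\ref{b}), the fixed points of $\mathcal T_t$ are exactly the $\Gamma$-invariant solutions of (\ref{E}) with measure $t\mu$ and momentum flux $tb$.

We claim that the fixed points are bounded in $\mathbf X$, uniformly in $t$. Suppose that a sequence of them, with parameters $t_n\to t$, tends to infinity. They solve (\ref{E}) with $\mu_n=t_n\mu+(1-t_n)\bar\mu$. By Theorem \ref{thm5} (i) and (ii), the set of concentration points is nonempty and its convex hull contains the origin. This set is $\Gamma$-invariant, so it has at least $k=k(\Gamma)$ points.

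In case (i), the convexity of $M_\kappa$ and the inequality $M_\kappa(\bar\mu)=4\pi(\kappa+2)\le M_\kappa(\mu)$ give $M_\kappa(\mu_n)\le M_\kappa(\mu)<8\pi k$. This contradicts Theorem \ref{thm5} (iii). In case (ii), we have $\mu_n\ge0$ and $\mu_n(\Sp)\le16\pi k(k-1)$. By Theorem \ref{thm5} (iv), $t\mu+(1-t)\bar\mu$ is a sum of $k$ atoms of mass $16\pi(k-1)$. This forces $t=1$, contrary to the assumption on $\mu$. The claim is proved.

It follows that the Leray-Schauder degree of $I-\mathcal T_t$ on a large ball is independent of $t$. By Theorem A the only fixed point of $\mathcal T_0$ is $0$. Since $\mathcal T_0$ is quadratic, this fixed point has index $1$. Hence $\mathcal T_1$ has a fixed point. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{thm2}:}
Let $\Gamma$ be the group preserving $\mu=\sum a_j\delta_{P_j}$ and $b$. Since $k(\Gamma)\ge2$, the existence part follows from Theorem \ref{thm4} (ii) and Theorem \ref{thm1}.

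Now let $\vp$ be an axisymmetric solution with $m=2$ and $a_1=a_2=a$. By (\ref{balance}) we may take the $P_j$ to be the poles. As in \cite{LLY1}, we use the variable $s=y_3$ and the function $U=-(1-s^2)\vp'(s)$. Then $w=2+U'$ and $U(\pm1)=0$. Testing (\ref{E}) with $s^2$ gives
\[
\frac{4a}3=2\pi\int_{-1}^1(2+U')(6s^2-2+2sU)\,ds=-2\pi\int_{-1}^1(U^2+8sU)\,ds,
\]
that is,
\begin{equation}\label{axi}
\int_{-1}^1(U+4s)^2\,ds=\frac2{3\pi}(16\pi-a).
\end{equation}
The left side is positive because $U$ is continuous and $U(1)=0$. So $a<16\pi$. \qed

\begin{rmk}\label{rmksharp}
By (\ref{axi}), the axisymmetric solutions with $b=0$ given by Theorem \ref{thm2} satisfy $U\to-4s$ in $L^2$ as $a\uparrow16\pi$. Thus they concentrate at both poles, and compactness fails at total weight $32\pi$.

For $k=4,6,12$, Gui and Hu \cite{GH} constructed solutions of $-\Delta\vp=\rho\,(e^\vp/\int e^\vp-\frac1{4\pi})$ which have the symmetry of the tetrahedron, octahedron and icosahedron, and blow up at the $k$ vertices as $\rho\to8\pi k$. They solve (\ref{KS}) with $\zeta=\rho e^\vp/\int e^\vp$, $\kappa=\frac\rho{4\pi}-2$ and $\nu=\mu=\kappa\zeta>0$. Here $\mu(\Sp)\to16\pi k(k-1)$, so equality occurs in Theorem \ref{thm5} (iv).
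\end{rmk}

\section{Classification of solutions with small weights}

In this section we prove Theorem \ref{thm3}. The main point is uniformity as $|b|\to\infty$. Let
\[
W(z)=\frac8{(1+|z|^2)^2},\quad z\in\R^2,\qquad\text{so that}\quad\int_{\R^2}W=8\pi,\quad\int_{\R^2}W^2=\frac{64\pi}3 .
\]
We use the following theorem of Chen and Li.

\medskip
\noindent\textbf{Theorem B (\cite{CL})} \emph{If $-\Delta\Phi=e^\Phi$ in $\R^2$ and $\int e^\Phi<\infty$, then $e^{\Phi(z)}=\tau^2W(\tau(z-z_0))$ for some $\tau>0$ and $z_0\in\R^2$.}
\medskip

By \emph{rescaling at $(Q,R)$} we mean passing from $\vp$ and $w$ to the functions $\vp(\exp_Q(Rz))$ and $R^2w(\exp_Q(Rz))$ of $z\in\R^2$. We first show that the momentum flux determines the position and the width of a strong jet.

\begin{lem}\label{lembubble}
Let $\vp_n$ solve (\ref{E}) with $\|\mu_n\|\to0$ and $|b_n|\to\infty$. Put
\[
Q_n=\frac{b_n}{|b_n|},\qquad r_n=\Big(\frac{64\pi}{3|b_n|}\Big)^{1/2},\qquad\varrho_n(y)=r_n+\dist(y,Q_n).
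\]
Along a subsequence, after rescaling at $(Q_n,r_n)$, we have $w_n\to W$ in $L^2_{loc}(\R^2)$ and $\nabla\vp_n\to\nabla\ln W$ locally uniformly. Moreover, on $\Sp$,
\begin{equation}\label{neck}
\lim_{L\to\infty}\limsup_{n\to\infty}\int_{\Sp\setminus B_{Lr_n}(Q_n)}|w_n|=0,
\end{equation}
\begin{equation}\label{wbound}
\|w_n\|_{L^4(B_{\varrho_n(y)/8}(y))}\le C\varrho_n(y)^{-3/2},\qquad|\nabla\vp_n(y)|\le C\varrho_n(y)^{-1}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lemL1}, $\int w_n^-\le4\pi\kappa+2\|\mu_n\|/\kappa$ for every $\kappa>0$. Since $\int w_n=8\pi$,
\begin{equation}\label{mass}
\int w_n^-\to0,\qquad\int|w_n|\to8\pi .
\end{equation}
Choose $r_n'$ and $Q_n'$ so that $\max_y\int_{B_{2r_n'}(y)}|w_n|=\ep_0$, with the maximum attained at $Q'_n$. Then $r_n'\to0$, since otherwise Lemma \ref{lemeps} and (\ref{bapprox}) would bound a subsequence of $b_n$.

We rescale at $(Q_n',r_n')$. By Lemma \ref{lemeps} the rescaled $w_n$ are bounded in $L^4$ on unit balls, uniformly with respect to the center. By (\ref{green}) the rescaled $\nabla\vp_n$ are then uniformly bounded, and by (\ref{E}) the rescaled $w_n$ are bounded in $W^{1,3/2}_{loc}$. Along a subsequence, $w_n\to w_*$ in $L^2_{loc}$ and, after subtracting constants, $\vp_n\to\Phi$ in $C^1_{loc}$. Here $w_*\ge0$, $\ep_0\le\int w_*\le8\pi$, $\nabla\Phi$ is bounded, and
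\[
-\Delta\Phi=w_*,\qquad-\Delta w_*+\dive(w_*\nabla\Phi)=0\qquad\text{in }\R^2 .
\]
In particular $w_*\in W^{1,4}_{loc}$. The function $e^\Phi$ also solves the second equation. Given $z_0$, apply Lemma \ref{lemFP} to $w_*-ce^\Phi$, with $c=w_*(z_0)e^{-\Phi(z_0)}\ge0$. It gives $w_*e^{-\Phi}\le c$ everywhere. As $z_0$ is arbitrary, $w_*e^{-\Phi}$ is a positive constant. By Theorem B, after multiplying $r_n'$ by a constant and moving $Q_n'$ by $O(r_n')$, we have $w_*=W$.

Since $\int W=8\pi$, (\ref{mass}) gives (\ref{neck}) for $(Q_n',r_n')$. The first bound in (\ref{wbound}), again for $(Q_n',r_n')$, follows from Lemma \ref{lemeps} when $\dist(y,Q_n')\ge Lr_n'$ with $L$ fixed and large. For the other points it was proved above. The second bound follows from the first and (\ref{green}).

Summing over dyadic annuli, we obtain
\[
\int_{\Sp\setminus B_{Lr_n'}(Q_n')}w_n^2\,\dist(y,Q_n')^l\le C(Lr_n')^{l-2},\qquad l=0,1 .
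\]
Hence the component of $\int w_n^2y$ along $Q_n'$ is $(\frac{64\pi}3+o(1))(r_n')^{-2}$. Since $\int W^2z\,dz=0$, its orthogonal component is $o(1/r_n')$. The error in (\ref{bapprox}) is $O((r_n')^{-1/2})$, so the same holds for $b_n$. Therefore $r_n/r_n'\to1$ and $\dist(Q_n,Q_n')=o(r_n)$, and we may replace $(Q_n',r_n')$ by $(Q_n,r_n)$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm3}:}
Take $\ep_*<4\pi$. Then $M_1(\mu)\le12\pi+\|\mu\|<16\pi$. The map $\vp\mapsto b$ is continuous by (\ref{b}), onto by Theorem \ref{thm4}, and proper by Theorem \ref{thm5}. It remains to show that it is injective if $\ep_*$ is small.

Suppose not. Then there are $\mu_n$ with $\|\mu_n\|\to0$ and corresponding solutions $\vp_n^1\ne\vp_n^2$ with the same momentum flux $b_n$. Let $\psi_n$ be a nonzero multiple of $\vp_n^1-\vp_n^2$, to be normalized below, and put $h_n=-\Delta\psi_n$. Subtracting the equations, and then the formulas (\ref{b}), we get
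\begin{equation}\label{diff}
-\Delta h_n+\dive(h_n\nabla\vp_n^1+w_n^2\nabla\psi_n)=0,
\end{equation}
\begin{equation}\label{diffb}
\int(w_n^1+w_n^2)\,h_n\,y=\int\Big(h_n+\tfrac12\nabla(\vp_n^1+\vp_n^2)\cdot\nabla\psi_n\Big)\,y .
\end{equation}
Here and below the superscripts on $w_n$ are indices. By (\ref{diff}), $h_n\in W^{1,4}$, so $h_n$ is continuous. After passing to a subsequence there are two cases.

\textbf{Case} 1. $b_n\to b\in\R^3$.

By Theorem \ref{thm5} and Theorem A, $\vp_n^1$ and $\vp_n^2$ converge in $W^{2,4}$ to the same $\vp_\alpha$, up to an additive constant. Normalize $\|h_n\|_\infty=1$. By (\ref{diff}), $h_n$ is bounded in $W^{1,4}$, so a subsequence converges uniformly to some $h=-\Delta\psi\ne0$.

The function $w_\alpha=2(1-|\alpha|^2)(1-\alpha\cdot y)^{-2}$ satisfies $\nabla\ln w_\alpha=\nabla\vp_\alpha$. So the limit of (\ref{diff}) says that $h-w_\alpha(\psi+c)$ solves the equation of Lemma \ref{lemFP} with $V=\nabla\vp_\alpha$, for every constant $c$. Choosing $c$ so that its integral vanishes, we obtain $-\Delta\psi=w_\alpha(\psi+c)$. Multiplying the standard metric by $w_\alpha/2$ gives a metric of curvature $1$, for which the eigenvalue $2$ of the Laplacian has multiplicity three. Hence, up to a constant, $\psi$ is a nontrivial linear combination of the three solutions $\partial\vp_\alpha/\partial\alpha_i$. The limit of (\ref{diffb}) says that the derivative of $b$ in this direction vanishes. This contradicts (\ref{bLandau}).

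\textbf{Case} 2. $|b_n|\to\infty$.

Lemma \ref{lembubble} applies to both sequences, with the same $Q_n$ and $r_n$. After rotations we may assume that $Q_n=Q$ is fixed. We normalize so that
\begin{equation}\label{norm}
|h_n|\le r_n^{1/2}\varrho_n^{-5/2}\quad\text{on }\Sp,\qquad\text{with equality at a point }y_n .
\end{equation}
Then
\begin{equation}\label{gradpsi}
|\nabla\psi_n|\le Cr_n^{1/2}\varrho_n^{-3/2}.
\end{equation}
Indeed, let $d=\dist(y,Q)$. For $d\le r_n$ this follows directly from the Green representation. For $d>r_n$ we use $\int h_n=0$ to write
\[
\nabla\psi_n(y)=\int\big(\nabla_yG(y,z)-\nabla_yG(y,Q)\big)h_n(z)\,dz .
\]
The kernel is at most $C\dist(z,Q)/d^2$ in $B_{d/2}(Q)$, and at most $C/\dist(y,z)+C/d$ outside. By (\ref{norm}), each region contributes at most $Cr_n^{1/2}d^{-3/2}$.

Let $R_n=\varrho_n(y_n)$. Along a subsequence, one of the following three alternatives holds. In each of them we rescale and multiply $h_n$ and $\psi_n$ by a common factor. By (\ref{wbound}), (\ref{norm}) and (\ref{gradpsi}), the vector field in (\ref{diff}) is then locally bounded in $L^4$ on the limiting domain. So $h_n$ is locally bounded in $W^{1,4}$, and a subsequence converges locally uniformly to a limit $h$. By the choice of $y_n$, $h\ne0$.

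(a) \emph{$R_n$ is bounded away from zero.} Let $h=\lim r_n^{-1/2}h_n$ on $\Sp\setminus\{Q\}$, so that $|h|\le\dist(\cdot,Q)^{-5/2}$. By (\ref{neck}) and (\ref{green}), away from $Q$ we have $w_n^2\to0$ and $\nabla\vp_n^1\to\nabla\Phi$ in $L^1_{loc}$, where $\Phi=-2\ln(1-y\cdot Q)$. Thus $\dive(e^\Phi\nabla(e^{-\Phi}h))=0$. Since $e^{-\Phi}$ vanishes to fourth order at $Q$, we have $e^{-\Phi}h\to0$ there. The maximum principle gives $h=0$, a contradiction.

(b) \emph{$R_n\to0$ and $R_n/r_n\to\infty$.} Let $h(z)=\lim r_n^{-1/2}R_n^{5/2}h_n(\exp_Q(R_nz))$ on $\R^2\setminus\{0\}$, so that $|h|\le|z|^{-5/2}$. By (\ref{neck}) and (\ref{green}), after rescaling at $(Q,R_n)$ we have $w_n^2\to0$ and $\nabla\vp_n^1\to-4z/|z|^2$ in $L^1_{loc}(\R^2\setminus\{0\})$. Thus
\[
\Delta h+4|z|^{-2}z\cdot\nabla h=0 .
\]
The function $1+|z|^{-4}$ solves the same equation. By the maximum principle on annuli, $|h|\le\ep(1+|z|^{-4})$ for every $\ep>0$. Again $h=0$.

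(c) \emph{$R_n/r_n$ is bounded.} We rescale at $(Q,r_n)$. The limits $h=-\Delta\psi$ on $\R^2$ satisfy $|h|\le(1+|z|)^{-5/2}$, $|\nabla\psi|\le C(1+|z|)^{-3/2}$ and
\[
-\Delta h+\dive(h\nabla\ln W+W\nabla\psi)=0 .
\]
In particular $h$ is integrable and $\psi$ is bounded. As in Case 1, Lemma \ref{lemFP} gives $h=W(\psi+c)$ for some constant $c$. Under stereographic projection, $\psi+c$ becomes a bounded solution of $-\Delta f=2f$ on the punctured sphere, hence a first spherical harmonic. So
\[
h=W\,\frac{c_0(1-|z|^2)+c_1z_1+c_2z_2}{1+|z|^2}.
\]

We now use (\ref{diffb}). Its right side is bounded, by (\ref{wbound}), (\ref{norm}) and (\ref{gradpsi}). On its left side, (\ref{mass}) and (\ref{norm}) give
\[
\int_{\Sp\setminus B_{Lr_n}(Q)}|w_n^1+w_n^2|\,|h_n|\,\dist(y,Q)^l\le CL^{l-5/2}r_n^{l-2},\qquad l=0,1 .
\]
We multiply the component of (\ref{diffb}) along $Q$ by $r_n^2$ and the orthogonal component by $r_n$. Letting $n\to\infty$ and then $L\to\infty$, we obtain
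\[
\int_{\R^2}Wh=0,\qquad\int_{\R^2}Wh\,z=0 .
\]
The second identity gives $c_1=c_2=0$. The first gives $c_0=0$, because $\int_0^\infty(1-t)(1+t)^{-5}\,dt=\frac16$. So $h=0$, a contradiction. The theorem is proved. \qed

\end{document}
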